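\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{\bf On the contraction of axially symmetric jets and the Trefftz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\te}{\theta}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\maketitle

\begin{abstract}
We compare axially symmetric free-streamline flows with their plane counterparts. We prove that the ideal jet from a circular orifice in a plane wall has a contraction coefficient strictly smaller than Kirchhoff's plane value $\pi/(\pi+2)$, which disproves a conjecture made by Trefftz in 1916. The round jet contracts strictly more than the plane one for every converging conical nozzle and every area ratio, in subsonic gases as well as in liquids. We also prove that the cavity drag coefficient of a cone is strictly smaller than that of the wedge with the same angle. Both inequalities come from exact identities, whose remainder is the integral of a positive function of the velocity.
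\end{abstract}

\section{Introduction}

The subject of this article is an old question of hydrodynamics: by how much does a jet of ideal fluid contract after leaving a round orifice? The corresponding question for a slit was answered by Kirchhoff \cite{K} in 1869. For a circle, quantitative information has come mainly from numerical computation.

The physical situation is as follows. An inviscid, weightless fluid approaches a conical nozzle of half-angle $\al\in(0,\pi/2]$, either along a pipe of radius $R>1$ or from an unbounded reservoir, in which case we put $R=\infty$. It leaves through an orifice of radius $1$ and forms a jet whose surface is at constant pressure. The flow is steady, irrotational and symmetric about an axis with direction $\mathbf e$. It occupies a region $\cD$, which is not known in advance, and its \emph{velocity potential} $\phi$ and speed $q=|\nabla\phi|$ satisfy
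\begin{subequations}\label{pb}
\begin{align}
&\dv\big(\rho(q)\nabla\phi\big)=0\quad\text{in }\cD,\label{pb1}\\
&\nabla\phi\text{ is tangent to }\partial\cD,\label{pb2}\\
&q=1\quad\text{on the free surface},\label{pb3}\\
&\nabla\phi\to\mathbf e\ \text{ downstream},\qquad \nabla\phi\to U\mathbf e\ \text{ upstream}.\label{pb4}
\end{align}
\end{subequations}
Here $U$ is a constant, and the density $\rho$ is a given function of the speed, identically $1$ for a liquid. The \emph{contraction coefficient} $C$ is the limiting cross-sectional area of the jet divided by the area of the orifice. The case $\al=\pi/2$, $R=\infty$, $\rho\equiv1$ is that of a hole in a plane wall.

In the companion problem of the infinite cavity, an unbounded stream meets a cone of half-angle $\al$, and the free surface leaves the rim of the cone. Condition (\ref{pb4}) is then replaced by
\begin{equation}
\nabla\phi\to\mathbf e\quad\text{at infinity},\tag{1.1d$'$}\label{pb5}
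\end{equation}
and the quantity of interest is the \emph{drag coefficient} $C_D$.

For plane flows both problems can be solved by the hodograph method. For a slit in a plane wall and for a flat plate one finds, respectively,
\[
C=\frac{\pi}{\pi+2}=0.6110\ldots,\qquad C_D=\frac{2\pi}{\pi+4}=0.8798\ldots.
\]
Von Mises \cite{Mi} computed $C$ for other angles and area ratios, Bobyleff found the drag of a wedge, and Chaplygin \cite{Ch} extended the method to subsonic gases. Accounts of this theory are given in \cite{BZ,Gi2}.

For axially symmetric flows there are no such explicit solutions, and the rigorous theory is largely qualitative. Existence results are due to Garabedian, Lewy and Schiffer \cite{GLS}, to Caffarelli and Friedman \cite{CF}, and to Alt, Caffarelli and Friedman \cite{ACF1,ACF2}; see \cite{Li} for recent work on gases. Uniqueness and comparison theorems were proved by Gilbarg \cite{Gi1} and Serrin \cite{Se}. As for the value of $C$ for a hole in a plane wall, the balance of momentum gives $C>1/2$. Trefftz \cite{Tr} placed it between $0.60$ and $0.62$ by a numerical calculation, and suggested that it is equal to the plane value. We call this assertion the \emph{Trefftz conjecture}. It was supported by the computations of Southwell and Vaisey \cite{SV} and of Rouse and Abul-Fetouh \cite{RA}, and the plane coefficients came to be widely used for round orifices. Later computations point the other way: Garabedian \cite{Ga} obtained $0.58$ and Bloch \cite{Bl} obtained $0.591$. Garabedian also found $C_D\approx0.827$ for a disc. As far as we know, none of these numbers comes with a proved error bound.

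We prove here that the Trefftz conjecture is false, and that the discrepancy has the same sign for all the nozzles and fluids described above. We are not aware of an earlier proof of either this inequality or the corresponding one for the drag. Following Garabedian \cite{Ga}, we work in $\R^{n+1}$, so that $n=1$ is the plane case and $n=2$ the physical one.

The obstacle to a comparison is that the hodograph transformation does not linearize the equations when $n\ge2$. The difference to be detected is also small, a few per cent according to \cite{Ga,Bl}, which leaves little room for estimates. We therefore look for an identity. Plane flows have infinitely many conservation laws, generated by the solutions of a linear equation in the hodograph plane. These were studied by Loewner \cite{Lo}, and they serve as entropies in the work of Morawetz \cite{Mo}. For an axially symmetric flow, each of them acquires a source term which involves no derivatives of the velocity. Our main observation is that the conservation law which computes the plane contraction coefficient has a source of one sign.

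In Section 2 we give a formulation which covers jets and cavities at once. In Section 3 we confine the velocity to a circular sector by means of the maximum principle, and deduce a form of Green's formula. The conservation law is constructed in Section 4, and Theorem \ref{tW} establishes the sign of its source.

In Section 5 we turn to the Trefftz conjecture. Theorem \ref{tjet} gives an exact formula for $1/C$ as a plane term plus a positive remainder, and shows that $C$ is smaller than the plane coefficient for the same angle and area ratio. Corollary \ref{ctr} is the case of a hole in a plane wall. In Section 6 we use the same conservation law to prove, in Theorem \ref{tcav}, the inequality for the drag. That proof needs no information on the growth of the cavity or on the rate of convergence in (\ref{pb5}). Explicit formulas for a liquid are collected in the Appendix.

Several questions are not settled here. They include a numerical enclosure of $C$ sharp enough to decide between the values in \cite{Ga} and \cite{Bl}, the monotonicity of $C$ in $n$, the case of re-entrant nozzles with $\al>\pi/2$, and the drag of plates which are not circular.

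\section{A common formulation of the two problems}

Let $n\ge1$ be an integer and $0<\al\le\pi/2$. Points of $\R^{n+1}$ are written $(x,X)$, with $x\in\R$ and $X\in\R^n$, and we put $r=|X|$ and $\mathbf e=(1,0)$.

The density $\rho$ is a smooth function of $q^2$ for $0\le q\le q_*$, where $q_*\ge1$. We assume that on this interval
\begin{equation}\label{rho}
\rho>0,\qquad\rho'\le0,\qquad\mu(q):=1+\frac{q\rho'(q)}{\rho(q)}>0,
\end{equation}
and we normalize by $\rho(1)=1$. Since $1-\mu$ is the square of the Mach number, the last inequality says that the flow is subsonic. Note that $(q\rho)'=\rho\mu>0$. By Bernoulli's law, the excess of the pressure over its value on the free surface is
\[
P(q):=\int_q^1t\rho(t)\,dt.
\]

In the $(x,r)$ half-plane, the free surface is a curve
\[
\cS=\{(x,\eta(x)):x\ge0\},
\]
where $\eta$ is positive and continuous on $[0,\infty)$, smooth on $(0,\infty)$, and $\eta(0)=1$. The point $(0,1)$ is called the \emph{lip}.

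For a \emph{jet}, the wall starts at the lip and runs in the direction $(-\cos\al,\sin\al)$. If $R=\infty$ it is a half-line. If $R<\infty$ it has a \emph{corner} where it reaches $r=R$, and continues along $r=R$ to $x=-\infty$. The curve $\Gamma$ is the union of the wall and $\cS$, and $\Om$ is the open region between $\Gamma$ and the axis. We require that $\eta(x)\to b\in(0,R)$ as $x\to\infty$. The contraction coefficient and the \emph{area ratio} are
\[
C:=b^n,\qquad m:=R^{-n}\in[0,1).
\]
In (\ref{pb4}), downstream means $x\to+\infty$, upstream means $|(x,X)|\to\infty$ with $x\le0$, and $U=0$ if $R=\infty$.

For a \emph{cavity flow}, the wall is the segment from the \emph{apex} $(-\cot\al,0)$ to the lip. The curve $\Gamma$ consists of the part of the axis to the left of the apex, the wall and $\cS$, and $\Om$ is the open region above $\Gamma$. The drag coefficient, referred to the area of the base of the cone, is
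\[
C_D:=2n\int_0^1P\,r^{n-1}\,dr,
\]
with $P$ evaluated on the wall.

In both cases $\cD\subset\R^{n+1}$ is the domain with meridian section $\Om$, and $\phi$ is a solution of (\ref{pb}) which depends only on $x$ and $r$. We require the usual properties of a classical solution:
\begin{enumerate}
\item[(i)] $\phi$ is smooth in $\overline\cD$, except possibly at the lip, the corner and the apex;
\item[(ii)] $\nabla\phi$ is continuous in $\overline\cD$, $q\le q_*$, and the limits at infinity are uniform;
\item[(iii)] along $\Gamma$, the velocity is a nonnegative multiple of the tangent which points downstream.
\end{enumerate}
Continuity of the velocity at the lip is the condition of smooth separation. At the corner and at the apex, continuity forces the velocity to vanish. Our results hold for every flow with these properties, and no existence or uniqueness theorem is used.

To treat the two problems together, we put
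\[
y:=\eps r,\qquad\text{where $\eps=-1$ for a jet and $\eps=1$ for a cavity flow},
\]
and from now on regard $\Om$ and $\Gamma$ as subsets of the $(x,y)$-plane. In both cases $\Om$ then lies above $\Gamma$, and the wall has inclination $\al$ next to the lip. We write
\[
(u,v):=(\phi_x,\phi_y)=q(\cos\te,\sin\te).
\]
Let $\partial_s$ and $\partial_\nu$ denote differentiation in the directions $(\cos\te,\sin\te)$ and $(-\sin\te,\cos\te)$. Where $q>0$ and $r>0$, irrotationality and (\ref{pb1}) take the form
\begin{equation}\label{nat}
\partial_\nu q=q\,\partial_s\te,\qquad
\partial_\nu\te=-\frac{\mu}{q}\,\partial_sq-(n-1)\frac{\sin\te}{y}.
\end{equation}

The \emph{stream function} is defined by
\[
d\psi=r^{n-1}\rho\,(u\,dy-v\,dx),\qquad\psi=0\ \text{ on }\Gamma.
\]
For a jet, $\psi$ has a constant value $Q$ on the axis. Evaluating the flux at the two ends gives
\begin{equation}\label{flux}
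Q=\frac Cn,\qquad U\rho(U)=mC.
\end{equation}
Since $mC<1$ and $q\rho$ is increasing, we have $0\le U<1$. For a cavity flow we put $Q=\infty$.

\section{An a priori estimate on the velocity in the fluid}

The estimate in this section is of a classical type. In particular, the link between the maximum of the speed and the convexity of a free streamline goes back to Brillouin, see \cite{BZ,Gi2}. We give the proof in the form in which it is needed.

\begin{theorem}\label{tapr}
Every jet and every cavity flow satisfies
\[
0<q<1,\qquad0<\te<\al\qquad\text{in }\Om.
\]
Moreover, $q<1$ on $\partial\Om\setminus\cS$, and $\te$ decreases strictly from $\al$ to $0$ along $\cS$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tapr}]
For any constant vector $\mathbf a\in\R^{n+1}$, differentiation of (\ref{pb1}) shows that $w=\mathbf a\cdot\nabla\phi$ satisfies
\begin{equation}\label{lin}
\partial_i(a_{ij}\partial_jw)=0\quad\text{in }\cD,\qquad
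a_{ij}=\rho\,\delta_{ij}+\frac{\rho'(q)}{q}\,\partial_i\phi\,\partial_j\phi.
\end{equation}
By (\ref{rho}) this equation is uniformly elliptic. The strong maximum principle and Hopf's boundary-point lemma \cite[Theorem 3.5 and Lemma 3.4]{GT} apply to it.

The limits of $q$ at infinity are at most $1$, and $q=1$ on $\cS$, so $q$ attains its supremum. Let $z_0$ be any point at which it does so, and take $\mathbf a=\nabla\phi(z_0)/q(z_0)$. Then $w\le q\le w(z_0)$ in $\cD$. If $w$ were constant, so would be $\nabla\phi$, which is impossible because the velocity at the lip is not $\mathbf e$. Hence $z_0\in\partial\cD$, and $z_0$ is neither the corner nor the apex. If $z_0$ is not the lip, then $\nabla w=\nabla q$ at $z_0$, and Hopf's lemma together with (\ref{nat}) gives
\[
q\,\partial_s\te=\partial_\nu q<0\quad\text{at }z_0.
\]
This cannot happen on a straight piece of the wall. Therefore the maximum of $q$ is $1$ and is attained exactly on $\cS$, and $\partial_s\te<0$ on $\cS$ away from the lip. Since $\cS$ is a graph, since $\te=\al$ at the lip, and since $\te\to0$ downstream, the assertion about $\cS$ follows. In particular
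\begin{equation}\label{bdy}
v\ge0,\qquad u\sin\al-v\cos\al\ge0\qquad\text{on }\Gamma.
\end{equation}

Next consider the solution $w=\eps\,\partial\phi/\partial X_1=vX_1/r$ of (\ref{lin}) in the connected set $\cD\cap\{X_1>0\}$. It vanishes for $X_1=0$, is nonnegative on the rest of the boundary by (\ref{bdy}), tends to $0$ at infinity, and is not identically $0$. Hence $v>0$ in $\Om$.

Finally consider, in $\cD$, the solution
\begin{equation}\label{w3}
w=u\sin\al-v\,\frac{X_1}{r}\cos\al
\end{equation}
of (\ref{lin}). Since $\cos\al\ge0$, it is nonnegative on $\partial\cD$ by (\ref{bdy}). Its limits at infinity are nonnegative, and the downstream limit is positive. Hence $w>0$ in $\cD$. Taking $X_1=r$, we obtain $q\sin(\al-\te)>0$ in $\Om$. Together with $v>0$, this gives $q>0$ and $0<\te<\al$, and the theorem is proved.
\end{proof}

We use this estimate to straighten the streamlines. Put
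\[
\xi:=x\cos\frac\al2+y\sin\frac\al2,\qquad\chi:=\te-\frac\al2,
\]
so that $|\chi|\le\pi/4$.

\begin{proposition}\label{pco}
The map $(\xi,\psi)$ is an orientation-preserving diffeomorphism of $\Om$ onto $\R\times(0,Q)$, and it extends to a homeomorphism of the closures. In these coordinates,
\begin{equation}\label{forms}
\begin{aligned}
r^{n-1}d\phi&=\frac{r^{n-1}q}{\cos\chi}\,d\xi+\frac{\tan\chi}{\rho}\,d\psi,\\
r^{n-1}dy&=\frac{r^{n-1}\sin\te}{\cos\chi}\,d\xi+\frac{\cos(\al/2)}{\rho q\cos\chi}\,d\psi.
\end{aligned}
\end{equation}
The velocity vanishes in $\overline\Om$ only at the corner or the apex.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pco}]
The inclination of $\Gamma$ lies in $[0,\al]$, so $\Gamma$ is a Lipschitz graph over the whole $\xi$-axis. Each line $\xi=\text{const}$ therefore meets $\Om$ in one segment for a jet, and in one half-line for a cavity flow. The derivative of $\psi$ along this line, away from $\Gamma$, is $r^{n-1}\rho q\cos\chi>0$. Thus $\psi$ increases along it from $0$ to $Q$, which proves the first assertion.

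If $ds,d\nu$ is the coframe dual to $\partial_s,\partial_\nu$, then
\begin{equation}\label{cof}
d\phi=q\,ds,\qquad d\psi=r^{n-1}\rho q\,d\nu,\qquad ds\wedge d\nu=dx\wedge dy.
\end{equation}
Also $d\xi=\cos\chi\,ds-\sin\chi\,d\nu$ and $dy=\sin\te\,ds+\cos\te\,d\nu$, and (\ref{forms}) follows.

The function $\psi$ is positive in $\Om$, vanishes on $\Gamma$, and satisfies the equation $\dv(r^{1-n}\rho^{-1}\nabla\psi)=0$ in the $(x,y)$-plane. By Hopf's lemma, $q>0$ on the straight pieces of the wall. At points of the axis which lie in $\cD$, we have $u>0$ because the function (\ref{w3}) is positive.
\end{proof}

The following form of Green's formula requires no rate of decay at infinity, and no control of the coefficient of $d\psi$ near the lip.

\begin{proposition}\label{pgr}
Let $\cA\,d\xi+\cB\,d\psi$ be a smooth $1$-form in $\Om$ whose exterior derivative is $h\,dx\wedge dy$, with $h\ge0$. Suppose that $\cA$ is bounded on bounded sets and extends continuously to all but finitely many points of $\partial\Om$. Suppose also that $\cB$ tends to constants $\cB_\pm$ as $\xi\to\pm\infty$, uniformly in $\psi$. Then, for every finite $\lambda\in(0,Q]$,
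\[
\lim_{T\to\infty}\int_{-T}^T\big(\cA(\xi,0)-\cA(\xi,\lambda)\big)\,d\xi+\lambda(\cB_+-\cB_-)=\iint_{\{\psi<\lambda\}}h\,dx\,dy,
\]
the value $+\infty$ being allowed.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pgr}]
Fix $T$ so large that $\cB$ is bounded for $|\xi|\ge T$, and apply Green's formula on the rectangle $|\xi|\le T$, $\delta\le\psi\le\lambda-\delta$. Let $\delta\to0$, using dominated convergence in the four line integrals and monotone convergence in the area integral. Then let $T\to\infty$.
\end{proof}

\section{A conservation law with a source of one sign}

The functions constructed in this section depend only on $\al$ and $\rho$. We use Chaplygin's variable and coefficient
\[
\sigma(q):=-\int_q^1\frac{\rho(t)}{t}\,dt,\qquad K:=\frac{\mu}{\rho^2}.
\]
As $q$ runs through $(0,1]$, $\sigma$ runs through $(-\infty,0]$, and $K$ stays between two positive constants $\kappa_0^2$ and $\kappa_1^2$. We pass freely between $q$ and $\sigma$, and values such as $V(1,0)$ always refer to the variables $(q,\te)$. Let
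\[
H:=\{0<q<1,\ 0<\te<\al\}.
\]

\begin{theorem}\label{tW}
There exist functions $W$ and $V$, smooth on $(0,1]\times[0,\al]$ except at $(q,\te)=(1,\al)$, which tend to $0$ uniformly as $q\to0$ and satisfy
\begin{gather}
\rho V_\te=qW_q,\qquad\rho qV_q=-\mu W_\te,\label{cr}\\
W(q,0)=W(q,\al)=0\ \ (q<1),\qquad W(1,\te)=\sin\te\ \ (\te<\al),\label{bc}\\
0\le W\le\sin\te.\label{bd}
\end{gather}
Moreover,
\begin{equation}\label{E}
E:=q\,(W\cos\te-W_\te\sin\te)>0\quad\text{in }H.
\end{equation}
\end{theorem}

The role of $E$ is explained by the next result.

\begin{proposition}\label{pom}
For a jet or a cavity flow, let
\[
\omega:=r^{n-1}W(q,\te)\,d\phi+V(q,\te)\,d\psi.
\]
Then
\[
d\omega=-\eps\,(n-1)\,r^{n-2}E(q,\te)\,dx\wedge dy\quad\text{in }\Om.
\]
\end{proposition}

We prove the theorem first and the proposition afterwards.

\begin{proof}[Proof of Theorem \ref{tW}]
In the variables $(\sigma,\te)$, the system (\ref{cr}) reads $V_\te=W_\sigma$, $V_\sigma=-KW_\te$. It leads to Chaplygin's equation
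\begin{equation}\label{cha}
W_{\sigma\sigma}+KW_{\te\te}=0.
\end{equation}
For $k\ge1$, let $\beta_k=k\pi/\al$, and let $Z_k$ be the solution of $Z''=\beta_k^2KZ$ which tends to $0$ as $\sigma\to-\infty$ and equals $1$ at $\sigma=0$. Comparison in the Riccati equation for $Z_k'/Z_k$ gives
\begin{equation}\label{Z}
0<Z_k\le e^{\kappa_0\beta_k\sigma},\qquad0<Z_k'\le\kappa_1\beta_kZ_k.
\end{equation}
With $c_k:=\frac2\al\int_0^\al\sin\te\,\sin\beta_k\te\,d\te$, we define
\begin{equation}\label{ser}
W:=\sum_{k\ge1}c_kZ_k\sin\beta_k\te,\qquad
V:=-\sum_{k\ge1}\frac{c_k}{\beta_k}Z_k'\cos\beta_k\te.
\end{equation}
By (\ref{Z}), these functions are smooth for $\sigma<0$, satisfy (\ref{cr}) and the first part of (\ref{bc}), and tend to $0$ uniformly as $\sigma\to-\infty$.

The remaining properties are obtained by smoothing the boundary data. For large $j$, let $h_j$ be a smooth nonincreasing function on $[0,\al]$ which equals $1$ on $[0,\al-1/j]$ and vanishes near $\al$. Define $W^j$ as in (\ref{ser}), using the sine coefficients of $h_j(\te)\sin\te$ in place of $c_k$. The odd $2\al$-periodic extension of $h_j\sin\te$ is smooth, so these coefficients decay faster than any power of $k$. Hence $W^j$ is a solution of (\ref{cha}) which is smooth up to the boundary of the half-strip, equals $h_j\sin\te$ for $\sigma=0$, and tends to $0$ with its gradient as $\sigma\to-\infty$. Since $\sin\te$ is a supersolution of (\ref{cha}), the maximum principle gives
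\begin{equation}\label{bdj}
0\le W^j\le\sin\te.
\end{equation}

We now apply a Darboux transformation, and put
\[
N^j:=W^j\cot\te-W^j_\te .
\]
Direct differentiation shows that
\[
N^j_{\te\te}=\big(\cot\te-\partial_\te\big)W^j_{\te\te}+\frac{2N^j}{\sin^2\te}.
\]
Since $K$ does not depend on $\te$, it follows that $N^j$ satisfies
\begin{equation}\label{N}
N_{\sigma\sigma}+KN_{\te\te}=\frac{2K}{\sin^2\te}\,N\quad\text{in }H.
\end{equation}
The function $N^j$ is continuous on the closed half-strip, vanishes for $\te=0$, and tends to $0$ uniformly as $\sigma\to-\infty$. For $\te=\al$ it equals $-W^j_\te$, which is nonnegative by (\ref{bdj}). For $\sigma=0$ it equals $-h_j'\sin\te\ge0$. As (\ref{N}) excludes a negative interior minimum, we conclude that $N^j\ge0$.

The sine coefficients of $h_j\sin\te$ are bounded by $2$ and converge to $c_k$. By (\ref{Z}), $W^j\to W$ with all derivatives, locally uniformly for $\sigma<0$. Moreover the $W^j$ are odd in $\te$, are uniformly bounded, and on any compact subinterval of $(-\al,\al)$ their boundary values are eventually equal to $\sin\te$. The Schauder estimates up to the boundary \cite[Chapter 6]{GT} show that $W$ is smooth up to $\sigma=0$, $|\te|<\al$, and equals $\sin\te$ there. By (\ref{cr}), $V$ is smooth there too. This proves (\ref{bc}), and (\ref{bd}) follows from (\ref{bdj}).

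Finally,
\[
N:=W\cot\te-W_\te=-\sin\te\;\partial_\te\Big(\frac{W}{\sin\te}\Big)
\]
is a nonnegative solution of (\ref{N}). If it vanished identically, then $W/\sin\te$ would not depend on $\te$, and the condition at $\te=\al$ would give $W\equiv0$, contrary to (\ref{bc}). By the strong maximum principle, $N>0$ in $H$. Since $E=qN\sin\te$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pom}]
By Theorem \ref{tapr}, $(q,\te)$ maps $\Om$ into $H$, so $\omega$ is smooth. From (\ref{cof}) and the relation $\partial_\nu y=\cos\te$,
\[
d\omega=r^{n-1}q\Big(\rho\,\partial_sV-\partial_\nu W-(n-1)\frac{W\cos\te}{y}\Big)\,dx\wedge dy.
\]
By the chain rule and (\ref{nat}),
\[
\rho\,\partial_sV-\partial_\nu W=\Big(\rho V_q+\frac\mu qW_\te\Big)\partial_sq+(\rho V_\te-qW_q)\,\partial_s\te+(n-1)\frac{W_\te\sin\te}{y}.
\]
The first two terms on the right vanish by (\ref{cr}). Since $r^{n-1}/y=\eps r^{n-2}$, the result follows.
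\end{proof}

\section{On the Trefftz conjecture}

With $V$ as in Theorem \ref{tW} and $V(0,0):=0$, define, for $0\le U\le1$,
\[
\Phi(U):=V(U,0)-V(1,0),\qquad M(U):=U\rho(U)\big(1+\Phi(U)\big).
\]
By Lemma \ref{lM} below, $M$ is an increasing bijection of $[0,1]$ onto itself. For $m\in[0,1)$ we may therefore put
\[
C_*(\al,m):=\frac1{1+\Phi(U_*)},\qquad\text{where }M(U_*)=m.
\]
This number depends on $\al$, $m$ and $\rho$, but not on $n$. We can now state our main result.

\begin{theorem}\label{tjet}
Every jet satisfies
\begin{equation}\label{id}
\frac1C=1+\Phi(U)+\frac{n(n-1)}{C}\iint_\Om r^{n-2}E(q,\te)\,dx\,dr.
\end{equation}
Consequently,
\[
C=C_*(\al,m)\quad\text{if }n=1,\qquad\qquad C<C_*(\al,m)\quad\text{if }n\ge2.
\]
\end{theorem}

\begin{remark}{\rm
The case $n=1$ identifies $C_*$ with the plane contraction coefficient, that is, with the coefficient of von Mises for a liquid and that of Chaplygin for a gas. For gases, the two flows being compared have the same density function $\rho$, and hence the same Mach number on the free surface.}
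\end{remark}

\begin{corollary}\label{ctr}
For a liquid jet from a circular hole in a plane wall, that is, for $n=2$, $\al=\pi/2$, $R=\infty$ and $\rho\equiv1$,
\[
\frac1C=\frac{\pi+2}{\pi}+\frac{2}{\pi C}\iint_\Om(1-q^2)\Big(\frac{t}{1-t^2}-\artanh t\Big)\,dx\,dr,
\]
where $t=2|\phi_r|/(1+q^2)\in(0,1)$. In particular
\[
C<\frac{\pi}{\pi+2},
\]
and the Trefftz conjecture is false.
\end{corollary}

\begin{remark}{\rm
The positivity of the integrand in Corollary \ref{ctr} is evident, since
\[
\frac{t}{1-t^2}-\artanh t=\sum_{j\ge1}\frac{2j}{2j+1}\,t^{2j+1}.
\]
In this case the maximum principle argument of Section 4 is therefore not needed.}
\end{remark}

The passage from (\ref{id}) to the comparison at a fixed area ratio uses the following lemma.

\begin{lemma}\label{lM}
The function $M$ is continuous and strictly increasing on $[0,1]$, with $M(0)=0$ and $M(1)=1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lM}]
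Continuity and the end values are clear. By (\ref{cr}),
\[
\Phi'(U)=-\frac{\mu(U)}{U\rho(U)}\,W_\te(U,0).
\]
By (\ref{bc}) and (\ref{bd}), $0\le W_\te(U,0)\le1$ and $W_\te(1,0)=1$. Hence $\Phi(U)>0$ for $U<1$. Since also $\rho(U)\ge\rho(1)=1$, we obtain
\[
M'(U)=\mu(U)\Big[\rho(U)\big(1+\Phi(U)\big)-W_\te(U,0)\Big]>0\quad\text{for }0<U<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tjet}]
By (\ref{forms}), $\omega=\cA\,d\xi+\cB\,d\psi$, where
\[
\cA=\frac{r^{n-1}qW}{\cos\chi},\qquad\cB=V+\frac{W\tan\chi}{\rho}.
\]
By Theorem \ref{tapr}, the lip is the only point of $\overline\Om$ at which $(q,\te)=(1,\al)$. Hence $\cA$ is bounded on bounded sets and continuous in $\overline\Om$ away from the lip and the corner. The limits $\xi\to+\infty$ and $\xi\to-\infty$ correspond to the downstream and upstream ends. In both limits $W\to0$, so that
\[
\cB_+=V(1,0),\qquad\cB_-=V(U,0).
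\]
As $\eps=-1$, Proposition \ref{pom} shows that Proposition \ref{pgr} applies, with $h=(n-1)r^{n-2}E$. We take $\lambda=Q$.

By (\ref{bc}), $\cA$ vanishes on the axis and on the wall. On $\cS$ we have $q=1$ and $W=\sin\te$, so that
\[
\int_\cS\cA\,d\xi=\int_\cS r^{n-1}\,dy=\int_b^1r^{n-1}\,dr=\frac{1-C}{n}.
\]
It follows that
\[
\frac{1-C}{n}-Q\,\Phi(U)=(n-1)\iint_\Om r^{n-2}E\,dx\,dr.
\]
Division by $Q=C/n$ gives (\ref{id}).

By Theorem \ref{tapr} and (\ref{E}), the last term of (\ref{id}) is positive if $n\ge2$, and it is $0$ if $n=1$. When $m=0$ we have $U=U_*=0$, and nothing more is needed. When $m>0$, we multiply (\ref{id}) by $U\rho(U)=mC$, and find that $M(U)=m$ if $n=1$ and $M(U)<m$ if $n\ge2$. By Lemma \ref{lM}, $U=U_*$ in the first case and $U<U_*$ in the second. Since
\[
C=\frac{U\rho(U)}{m},\qquad C_*=\frac{U_*\rho(U_*)}{m},
\]
and $q\rho$ is strictly increasing, the theorem follows.
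\end{proof}

\begin{proof}[Proof of Corollary \ref{ctr}]
Substitute formulas (\ref{a1}) and (\ref{a2}) of the Appendix into (\ref{id}), with $U=0$.
\end{proof}

\section{On the drag of a cone}

With $W$ as in Theorem \ref{tW}, let
\[
\Lambda:=1+W_{q\te}(1,0).
\]
Since $W_\te(q,0)\le1=W_\te(1,0)$, we have $\Lambda\ge1$.

\begin{theorem}\label{tcav}
Every cavity flow satisfies
\begin{equation}\label{idc}
C_D=\frac2\Lambda\Big(1-n(n-1)\iint_\Om r^{n-2}E(q,\te)\,dx\,dr\Big).
\end{equation}
Thus $2/\Lambda$ is the drag coefficient of the wedge of half-angle $\al$, and for $n\ge2$ the drag coefficient of the cone is strictly smaller. In particular, for a circular disc in a liquid,
\[
C_D<\frac{2\pi}{\pi+4}.
\]
\end{theorem}

\begin{remark}{\rm
The cavity is unbounded, so the integral of $\omega$ along $\cS$ need not converge. We subtract $\omega$ from the exact form $r^{n-1}dy$, and compare the result with the flux of momentum along a distant streamline. This avoids any use of the asymptotic shape of the cavity.}
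\end{remark}

\begin{proof}[Proof of Theorem \ref{tcav}]
Here $\eps=1$ and $y=r$. Consider the forms
\[
\omega_0:=r^{n-1}P\,dy+u\,d\psi,\qquad\omega_1:=r^{n-1}dy-\omega.
\]
The first expresses the balance of axial momentum, and it is closed because
\[
d\omega_0=r^{n-1}\big(\partial_xP+\rho\,(uu_x+vu_y)\big)\,dx\wedge dy,\qquad
uu_x+vu_y=q\,\partial_xq.
\]
By Proposition \ref{pom}, $d\omega_1=(n-1)r^{n-2}E\,dx\wedge dy$. By (\ref{forms}), the coefficients of $d\xi$ in the two forms are
\[
\cA_0=\frac{r^{n-1}P\sin\te}{\cos\chi},\qquad
\cA_1=\frac{r^{n-1}(\sin\te-qW)}{\cos\chi}.
\]
They are nonnegative and bounded on bounded sets. By Theorem \ref{tapr} and Proposition \ref{pco}, they are continuous in $\overline\Om$ away from the apex and the lip. By (\ref{pb5}) and (\ref{forms}), the coefficients of $d\psi$ tend to $1$ and to $1-V(1,0)$, respectively, at both ends. Thus Proposition \ref{pgr} applies to each form, with $\cB_+=\cB_-$.

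Both $\cA_0$ and $\cA_1$ vanish on the axis and on $\cS$, while $W=0$ on the wall. Hence
\[
\int_\R\cA_0(\xi,0)\,d\xi=\frac{C_D}{2n},\qquad
\int_\R\cA_1(\xi,0)\,d\xi=\int_0^1r^{n-1}\,dr=\frac1n.
\]
It follows that, for every $\lambda>0$,
\begin{align}
\int_\R\cA_0(\xi,\lambda)\,d\xi&=\frac{C_D}{2n},\label{c0}\\
\int_\R\cA_1(\xi,\lambda)\,d\xi&=\frac1n-(n-1)\iint_{\{\psi<\lambda\}}r^{n-2}E\,dx\,dr.\label{c1}
\end{align}

It remains to let $\lambda\to\infty$. Since $W$ vanishes for $\te=0$, the function $Y:=W/\sin\te$ is smooth near $(q,\te)=(1,0)$. It satisfies $Y(1,\te)=1$ and $Y(q,0)=W_\te(q,0)$. Since $P(1)=0$ and $P'(1)=-1$, the mean value theorem gives
\[
\frac{\cA_1}{\cA_0}=\frac{1-qY(q,\te)}{P(q)}\longrightarrow1+Y_q(1,0)=\Lambda\qquad\text{as }(q,\te)\to(1,0)\text{ in }H.
\]
As $\psi$ is bounded on bounded sets, the whole streamline $\psi=\lambda$ recedes to infinity as $\lambda\to\infty$. By (\ref{pb5}), $(q,\te)\to(1,0)$ uniformly on it. Since $\cA_0\ge0$, we deduce from (\ref{c0}) that the left side of (\ref{c1}) tends to $\Lambda C_D/(2n)$. Monotone convergence on the right side now gives (\ref{idc}).

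The strict inequality for $n\ge2$ follows from Theorem \ref{tapr} and (\ref{E}). For the disc in a liquid, $\Lambda=1+4/\pi$ by (\ref{a1}), and the proof is complete.
\end{proof}

\section{Appendix}

We compute the quantities of Sections 4--6 for a liquid. In this case $\sigma=\log q$, $K=1$ and $Z_k=q^{\beta_k}$. With $f:=qe^{i\te}=u+iv$, the series (\ref{ser}) become
\[
W=\Im G(f),\qquad V=-\Re G(f),\qquad G(f):=\sum_{k\ge1}c_kf^{\beta_k}.
\]
Thus $\Phi(U)=G(1)-G(U)$ and $W_\te=\Re\big(fG'(f)\big)$. Abel summation of the series for $G(1)$ gives the classical value
\[
\frac{1}{C_*(\al,0)}=1+\frac1\al\int_0^\al\sin\te\,\cot\frac{\pi\te}{2\al}\,d\te.
\]

Now let $\al=\pi/2$. Then $\beta_k=2k$ and $c_k=\frac2\pi(-1)^{k-1}\frac{4k}{4k^2-1}$, so that
\begin{align*}
G(f)&=\frac2\pi\Big[1+\Big(f-\frac1f\Big)\arctan f\Big],\\
fG'(f)&=\frac2\pi\Big[\Big(f+\frac1f\Big)\arctan f+\frac{f^2-1}{f^2+1}\Big].
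\end{align*}
It follows that
\begin{equation}\label{a1}
\Phi(U)=\frac2\pi\Big(\frac1U-U\Big)\arctan U,\qquad\Phi(0)=\frac2\pi,\qquad\Lambda=1+\frac4\pi.
\end{equation}
In the expression $E=u\,\Im G-v\,\Re(fG')$, the terms containing $\Re\arctan f$ cancel, and there remains
\[
E=\frac2\pi(1-q^2)\Big[\frac{v(1+q^2)}{|1+f^2|^2}-\Im\arctan f\Big].
\]
With $t:=2v/(1+q^2)$, we have $|1+f^2|^2=(1+q^2)^2(1-t^2)$ and $\Im\arctan f=\frac12\artanh t$. Therefore
\begin{equation}\label{a2}
E=\frac{1-q^2}{\pi}\Big(\frac{t}{1-t^2}-\artanh t\Big).
\end{equation}

\end{document}
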